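\documentclass[a4paper,10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.8cm]{geometry}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cP}{\mathcal{P}}
\renewcommand{\Re}{\operatorname{Re}}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{defi}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}

\title[Non-uniqueness for surface diffusion]{Conical singularities and non-uniqueness for the surface diffusion flow}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Surface diffusion, Self-similar solutions, Non-uniqueness.}

\begin{document}

\begin{abstract}
A closed hypersurface moving by surface diffusion need not have a unique continuation past its first singularity. For $n\in\{3,4,5\}$ and every $m$, we construct a smooth embedded $n$-sphere in $\R^{n+1}$ whose evolution becomes singular at one point and then continues in $m$ ways as a sphere and in $m$ ways as $S^1\times S^{n-1}$. In $\R^3$ we construct a closed surface with one conical point that evolves both into spheres and into tori. All these solutions are smooth outside a single point of space-time, preserve volume, and satisfy the area dissipation identity.
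\end{abstract}

\maketitle

\section{Introduction}
A heated solid can change shape through the migration of atoms along its boundary. Mullins \cite{Mu} described this process by the \emph{surface diffusion flow}
\begin{equation}\label{SD}
V=-\Delta H .
\end{equation}
The unknown is a family of hypersurfaces $\Gamma_t\subset\R^{n+1}$ with unit normal $\nu$, normal velocity $V$, mean curvature vector $H\nu$ and Laplace--Beltrami operator $\Delta$. We ask whether the initial hypersurface still determines the evolution after a singularity has formed, and we do so in a very restrictive class of solutions.

\begin{defi}\label{def}
Let $I\ni0$ be an interval. A family of compact sets $(\Gamma_t)_{t\in I}$ is a solution with an isolated singularity if, away from the point $(X,t)=(0,0)$, it is a smooth family of embedded hypersurfaces satisfying \eqref{SD}, and if its area and enclosed volume are continuous on $I$.
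\end{defi}

Such a solution has constant volume, and for all $t_1<t_2$ in $I$ it satisfies
\[
\operatorname{Area}(\Gamma_{t_2})+\int_{t_1}^{t_2}\!\!\int_{\Gamma_t}|\nabla H|^2\,dt=\operatorname{Area}(\Gamma_{t_1}).
\]

A smooth closed hypersurface has a unique evolution for as long as it stays smooth \cite{EMS}. The scaling of \eqref{SD} is $(X,t)\mapsto(\rho X,\rho^4t)$, so cones are critical initial data. Koch and Lamm \cite{KL} proved well-posedness in the class of graphs with small Lipschitz constant. Cones also appear at singular times, as in the self-similar pinch-off computed in \cite{BBW,WMVD}.

For second order flows, conical singularities are known to destroy uniqueness. For mean curvature flow this was found for double cones in \cite{ACI}, and for smooth non-compact data by Angenent, Ilmanen and Vel\'azquez \cite{AIV,Il} and by Ilmanen and White \cite{IW}. Closed examples follow from \cite{CDS,LZ}. For Ricci flow see \cite{AK}. We know of no earlier example of this kind for \eqref{SD}, which has no comparison principle and no level set formulation. Our main result provides closed ones.

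\begin{theorem}\label{thm:main}
Let $n\in\{3,4,5\}$ and $m\in\mathbb N$. There are $T>0$ and $2m$ solutions on $[-T,T]$, in the sense of Definition~\ref{def}, with the following properties. They start from the same smooth embedded $n$-sphere in $\R^{n+1}$, coincide for $t\le0$, and are pairwise different at every $t>0$. For $t>0$, $m$ of them are diffeomorphic to $S^n$ and the other $m$ to $S^1\times S^{n-1}$.
\end{theorem}

In the physical dimension we obtain the same loss of uniqueness when the conical point is present initially.

\begin{theorem}\label{thm:R3}
For every sufficiently small $\alpha>0$ there is a compact surface $N\subset\R^3$, smooth away from $0$ and equal near $0$ to the cone $\{|X_3|=\tan\alpha\,|(X_1,X_2)|\}$, which is the initial datum of two solutions on some interval $[0,T]$ in the sense of Definition~\ref{def}. For $t>0$ one consists of spheres and the other of tori.
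\end{theorem}

The proofs have two independent parts. The first concerns self-similar solutions. For $\sigma=\pm1$, the family $M_t=(4|t|)^{1/4}\Sigma$ solves \eqref{SD} for $\sigma t>0$ if and only if
\begin{equation}\label{SS}
\Delta H+\sigma X\cdot\nu=0\qquad\text{on }\Sigma .
\end{equation}
We call $\Sigma$ a \emph{shrinker} ($\sigma=-1$) or an \emph{expander} ($\sigma=1$) \emph{asymptotic to the cone} $C$ if it is a smooth properly embedded solution of \eqref{SS}, $0\notin\Sigma$, and $\eps\Sigma\to C$ as $\eps\to0$, smoothly and with multiplicity one on compact subsets of $\R^{n+1}\setminus\{0\}$.

Write $\R^{n+1}=\R^{k+1}\times\R^{l+1}$, and let $x,y\ge0$ be the norms of the two components of $X$. An $O(k+1)\times O(l+1)$-invariant hypersurface is described by a \emph{profile curve} in the $(x,y)$-quadrant. It has \emph{type I} if this curve runs from the positive $y$-axis to infinity, and \emph{type II} if it runs from the positive $x$-axis to infinity. Put $\phi_*=\arctan\sqrt{l/k}$, and let $C_\alpha$ be the cone whose profile is the ray with polar angle $\phi_*+\alpha$. The cone $C_0$ is minimal.

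\begin{theorem}\label{thm:ss}
Let $k,l\ge1$ and $n=k+l+1\le5$, and put $\omega=\sqrt{2(n-1)-n^2/4}$.
\begin{itemize}
\item[$i)$] There are infinitely many shrinkers of type I, asymptotic to cones $C_{\alpha_j}$ with $\alpha_j\to0$.
\item[$ii)$] There is a constant $c_0$ such that, for small $\alpha\neq0$, at least $\frac{2\omega}{n\pi}\log\frac1{|\alpha|}-c_0$ expanders of each type are asymptotic to $C_\alpha$. Infinitely many of each type are asymptotic to $C_0$.
\end{itemize}
\end{theorem}

The second part is a localization, which inserts one shrinker and finitely many expanders with a common cone into closed solutions.

\subsection{Overview of the arguments}
\subsubsection{Profiles with a small neck}
A solution of \eqref{SS} with a neck of size $a\ll1$ resembles, at that scale, a minimal hypersurface. This hypersurface oscillates around $C_0$, as in Alencar \cite{Al}. At unit scale the profile therefore differs from $C_0$ by an amount $a^{n/2}$, with a phase $\omega\log a$. Matching it to a conical end selects a sequence of neck sizes. This mechanism is the one used in \cite{AIV,AK}, and the underlying spiral goes back to Joseph and Lundgren \cite{JL}. Related matchings appear in \cite{CRS,Sa}.

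\subsubsection{The two additional modes}
As \eqref{SS} has order four, its linearization at $C_0$ has two more modes at the vertex. One changes $H$ by a constant, and the other is a point source of volume. The matching requires a non-degeneracy property for each. We obtain the first from the Phragm\'en--Lindel\"of principle and the second from a Mellin--Barnes integral.

\subsubsection{Closed solutions}
Self-similar solutions were localized in order to disprove uniqueness by Jia and \v Sver\'ak \cite{JS}, under a spectral assumption. Conical shrinkers of second order flows were inserted into closed solutions in \cite{St,LZ}. We treat both sides of the singular time by one linear argument. It uses only the discreteness of the spectrum outside a disc, so the stability of our profiles plays no role.

\subsubsection{Final remarks}
Taking products with Euclidean factors in Theorem~\ref{thm:ss} gives smooth, properly embedded, non-compact initial data with non-unique continuation in every dimension $n\ge3$. We do not decide whether uniqueness can fail for \emph{smooth} initial surfaces in $\R^3$, and we make no claim that our singularities are stable.

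\section{ODE analysis}\label{sec:ode}
In this section we describe the profile curves that leave the $y$-axis close to the origin, and those that have a conical end. We work either under the assumption
\begin{equation}\label{hyp}
k,l\ge1,\qquad n=k+l+1\le5,
\end{equation}
or with $(k,l)=(1,0)$ and $n=2$. In the latter case $y$ may a priori have either sign.

\subsection{Profile curves}
Parametrize the profile by arclength $s$, with tangent $(\cos\theta,\sin\theta)$ and normal $(-\sin\theta,\cos\theta)$. Put $w=X\cdot\nu=y\cos\theta-x\sin\theta$. Then \eqref{SS} reads
\begin{equation}\label{ode}
\theta'=H-k\frac{\sin\theta}{x}+l\frac{\cos\theta}{y},\qquad H'=\frac{J}{x^ky^l},\qquad J'=-\sigma x^ky^lw .
\end{equation}

\begin{lemma}\label{lem:axis}
For $a>0$ and $h,\sigma\in\R$, system \eqref{ode} has a local solution with $(x,y,\theta,H,J)=(0,a,0,h,0)$ at $s=0$. It depends smoothly on $(a,h,\sigma)$ and generates a smooth hypersurface.
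\end{lemma}
\begin{proof}
Use $x$ as the variable, and set $v=\sin\theta$, $c=\sqrt{1-v^2}$ and $\mathcal K[f](x)=x\int_0^1\rho^kf(\rho x)\,d\rho$. The problem becomes
\[
y=a+\int_0^x\frac vc,\qquad v=\mathcal K\Big[H+\frac{lc}{y}\Big],\qquad H=h-\sigma\int_0^x\frac1{cy^l}\,\mathcal K\Big[y^l\Big(y-\frac{xv}{c}\Big)\Big].
\]
The right-hand side is a contraction near $(a,0,h)$ among bounded holomorphic functions on a small disc, with $y,H$ even and $v$ odd. It is smooth in the parameters. Since $y$ is even and analytic, the hypersurface is smooth.
\end{proof}

Let $(r,\varphi)$ be polar coordinates in the $(x,y)$-plane, and set
\[
\beta=\theta-\varphi,\qquad\Theta(\varphi)=\cos^k\varphi\,\sin^l\varphi,\qquad g(\varphi)=\partial_\varphi\log\Theta=l\cot\varphi-k\tan\varphi .
\]
Then $w=-r\sin\beta$ and
\begin{equation}\label{polar}
r'=\cos\beta,\qquad r\varphi'=\sin\beta,\qquad r\beta'=rH+g\cos\beta-n\sin\beta .
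\end{equation}
Where $\cos\beta>0$ we use $r$ as the variable. With $\psi=\varphi-\phi_*$, $D=r\partial_r$ and $W=\sqrt{1+(D\psi)^2}$, we have $D\psi=\tan\beta$ and
\begin{equation}\label{sysY}
D^2\psi=W^2(g-nD\psi+WrH),\qquad\partial_rH=\frac{WJ}{r^{n-1}\Theta},\qquad\partial_rJ=\sigma r^n\Theta D\psi .
\end{equation}
This is a first order system for $Y=(\psi,D\psi,H,J)$. Since $g(\phi_*)=0$, it has the solution $Y=0$.

\subsection{Linearized equation}
Let $\Theta_*=\Theta(\phi_*)$ and $Q(\gamma)=\gamma^2+n\gamma-g'(\phi_*)$. The linearization of \eqref{sysY} at zero is
\begin{equation}\label{lin}
rH=Q(D)\psi,\qquad J=\Theta_*r^{n-1}\partial_rH,\qquad\partial_rJ=\sigma\Theta_*r^nD\psi .
\end{equation}
Equivalently,
\begin{equation}\label{lin4}
P(D)\psi=\sigma r^4D\psi,\qquad P(\gamma)=(\gamma-1)(\gamma+n-3)Q(\gamma).
\end{equation}
If $(k,l)=(1,0)$, then $Q(\gamma)=(\gamma+1)^2$. Under \eqref{hyp} we have $g'(\phi_*)=-2(n-1)$, so the roots of $Q$ are
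\[
\lambda=-\tfrac n2+i\omega\quad\text{and}\quad\bar\lambda,\qquad\omega>0 .
\]
For $\gamma=1$, and under \eqref{hyp} also for $\gamma=\lambda$, equation \eqref{lin4} has the solution
\begin{equation}\label{frob}
\psi_\gamma=\sum_{j\ge0}c_jr^{\gamma+4j},\qquad c_0=1,\qquad c_{j+1}=\frac{\sigma(\gamma+4j)}{P(\gamma+4j+4)}\,c_j .
\end{equation}
Here $|c_j|\le C^j/(j!)^3$, so the series converges for all $r>0$. We put
\[
\Psi_{A,b}=\Re(A\psi_\lambda)+\frac{b}{Q(1)}\psi_1,\qquad A\in\mathbb C,\ b\in\R .
\]
When $n=2$ only $\Psi_{0,b}$ is used.

Assume \eqref{hyp}. To any real function $\psi$ we associate its amplitude $z=(i\omega)^{-1}r^{-\lambda}(D-\bar\lambda)\psi$. It satisfies
\begin{equation}\label{amp}
\psi=\Re(zr^\lambda),\qquad D\psi=\Re(\lambda zr^\lambda),\qquad Dz=(i\omega)^{-1}r^{-\lambda}Q(D)\psi .
\end{equation}

\begin{lemma}\label{lem:char}
Assume \eqref{hyp}. Then $\Psi_{A,b}$ is the only solution of \eqref{lin} with $(z,H,J)\to(A,b,0)$ as $r\to0$.
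\end{lemma}
\begin{proof}
By \eqref{frob}, $\Psi_{A,b}$ has $z=A+o(1)$, $H=b+O(r^{3-n/2})$ and $J=O(r^{1+n/2})$. Suppose that a solution has $(z,H,J)\to0$, and let $S=\sup_{(0,r]}|z|$. Integrating \eqref{lin} and \eqref{amp} from $0$ gives in turn $|J|\le CSr^{1+n/2}$, $|H|\le CSr^{3-n/2}$ and $S\le CSr^4$. Hence the solution vanishes.
\end{proof}

\subsection{Profiles with a small neck}
Assume \eqref{hyp} in this subsection. By \eqref{sysY} and \eqref{amp}, as long as $r^{-n/2}|z|$ is small,
\begin{equation}\label{Dz}
|Dz|\le Cr^{1+n/2}|H|+Cr^{-n/2}|z|^2 .
\end{equation}
The next lemma is classical, see \cite{Al,Il}. We include its short proof.

\begin{lemma}\label{lem:min}
The solution of Lemma~\ref{lem:axis} with $(a,h,\sigma)=(1,0,0)$ is global, and for $s>0$ it lies in the open quadrant and has $r'>0$. Moreover $r\to\infty$, and its amplitude $z_0(r)$ tends to a limit $A_0\ne0$.
\end{lemma}
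\begin{proof}
Here $H\equiv0$, so \eqref{polar} gives $r(\Theta\cos\beta)'=n\Theta\sin^2\beta$. Initially $\Theta\cos\beta=0$ and $\beta=-\pi/2$. Thus $\Theta\cos\beta$ is positive and non-decreasing for $s>0$. After any positive time, $(\varphi,\beta)$ therefore stays in a compact subset of $(0,\frac\pi2)\times(-\frac\pi2,\frac\pi2)$. In particular the solution is global and $r\to\infty$.

In the time $\log r$ the system for $(\varphi,\beta)$ is autonomous. By LaSalle's principle the orbit tends to $(\phi_*,0)$, the only invariant subset of $\{\beta=0\}$. This equilibrium has eigenvalues $\lambda,\bar\lambda$, so $r^{-n/2}|z_0|=O(r^{-1})$. Also $z_0$ never vanishes, since the orbit is not constant. By \eqref{Dz}, $|D\log z_0|=O(r^{-1})$, and so $\log z_0$ converges.
\end{proof}

\begin{prop}\label{prop:in}
Fix $\sigma=\pm1$ and $B,R>0$. For small $a>0$ and $|b|\le B$, put $\delta=a^{n/2}$ and consider the solution of Lemma~\ref{lem:axis} with $h=\delta b$. It reaches $r=R$ through the open quadrant with $r$ strictly increasing, and
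\[
Y(R)=\delta\big(\Psi_{A_0a^{-i\omega},\,b}+o(1)\big)\qquad\text{as }a\to0,
\]
uniformly in $b$. Here a solution of \eqref{lin} is identified with its value $Y(R)\in\R^4$.
\end{prop}
\begin{proof}
\emph{Step 1: the neck.} Dilated by $1/a$, the curve is the solution of Lemma~\ref{lem:axis} with parameters $(1,a\delta b,\sigma a^4)$. It converges smoothly on compact intervals to the curve of Lemma~\ref{lem:min}. The latter has $\theta'(0)>0$, so $r'>0$ persists also near $s=0$. For each fixed $L>1$, the convergence and the last two equations of \eqref{ode} give, at $r=La$,
\begin{equation}\label{atL}
z=\delta a^{-i\omega}(z_0(L)+o(1)),\qquad H=\delta b+O_L(a^3),\qquad J=O_L(a^{n+1}).
\end{equation}

\emph{Step 2: the intermediate region.} Suppose that $|z|\le2|A_0|\delta$ on $[La,r]$, where $r\le1$. Then $|\psi|+|D\psi|\le CL^{-n/2}$ there, which is small for large $L$. Integrating \eqref{sysY} from $La$, and using \eqref{atL} and $n<6$, we get
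\begin{equation}\label{JH}
|J|\le C_L\delta r^{1+n/2},\qquad|H-\delta b|\le C_L\delta r^{3-n/2}.
\end{equation}
Hence \eqref{Dz} gives, for $L\le L'\le r/a$,
\begin{equation}\label{zL}
|z(r)-z(L'a)|\le\delta\big(C_{L,B}\,r^{1+n/2}+C(L')^{-n/2}\big),
\end{equation}
with $C$ independent of $L$. Choose $L$ large, then $r_0$ small, and then $a$ small. With $L'=L$, \eqref{atL} and \eqref{zL} improve the assumed bound to $|z|\le\frac32|A_0|\delta$ for $r\le r_0$. By continuity, the solution reaches $r_0$, and \eqref{JH} and \eqref{zL} hold on $[La,r_0]$.

\emph{Step 3: the limit.} Take any sequence with $a\to0$, $b\to b_\infty$ and $A_0a^{-i\omega}\to A$. Since $Y(r_0)=O(\delta)$, the solution reaches $R$. Along a subsequence, $Y/\delta$ converges locally uniformly on $(0,\infty)$ to a solution of \eqref{lin}. By \eqref{JH}, the limit has $(H,J)\to(b_\infty,0)$ at the origin. Apply \eqref{atL} with $L'$ in place of $L$, and in \eqref{zL} let first $a\to0$ and then $L'\to\infty$. This shows that the limit has $|z-A|\le Cr^{1+n/2}$. By Lemma~\ref{lem:char} it is $\Psi_{A,b_\infty}$. The claim follows by compactness of the set of parameters $(A,b_\infty)$.
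\end{proof}

\subsection{Conical ends}
We now allow $(k,l)=(1,0)$ again. For large $r$ the convenient unknowns are $\psi$ and
\[
Z=\big(w,\ r^{2/3}\theta',\ r^{1/3}H'\big).
\]
By \eqref{polar}, $\theta'=H+q/r$ with $q(\varphi,\beta)=g\cos\beta-(n-1)\sin\beta$. So for fixed $r$, $Y\mapsto(\psi,Z)$ is a diffeomorphism near zero. Let $\mathcal E_\sigma$ be the space of real solutions of \eqref{lin} for which $\psi$ and the linearization of $Z$ are bounded as $r\to\infty$.

\begin{prop}\label{prop:out}
We have $\dim\mathcal E_{-1}=2$ and $\dim\mathcal E_1=3$. For large $R$ there are a smooth submanifold $\mathcal W_\sigma\subset\R^4$ through $0$, with tangent space $\mathcal E_\sigma$, and a smooth function $\alpha$ on it, with the following properties.
\begin{itemize}
\item[$i)$] If $Y(R)\in\mathcal W_\sigma$, the solution of \eqref{sysY} exists on $[R,\infty)$, and $D^j(\psi-\alpha)=O(r^{-1})$ for all $j\ge0$.
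\item[$ii)$] The map $Y(R)\mapsto\psi$ is smooth from $\mathcal W_\sigma$ to $L^\infty(R,\infty)$.
\item[$iii)$] The differential of $\alpha$ at $0$ is $\psi\mapsto\lim_{r\to\infty}\psi(r)$, and it is not zero.
\end{itemize}
\end{prop}
\begin{proof}
Let $\eps=r^{-1/3}$, so that $\sin\beta=-\eps^3Z_1$. Denote by a dot the derivative in $\tau=\frac34r^{4/3}$. From \eqref{ode} and \eqref{polar},
\begin{align*}
\dot\psi&=-\eps^7Z_1/\cos\beta,\qquad\dot Z_1=-Z_2,\\
\dot Z_2&=\tfrac23\eps^4Z_2+\big(Z_3+\eps^4q_\beta Z_2+\eps^5((q_\varphi-q_\beta)\sin\beta-q\cos\beta)\big)/\cos\beta,\\
\dot Z_3&=\tfrac13\eps^4Z_3-\big(\sigma Z_1+\eps^4((n-1)\cos\beta+g\sin\beta)Z_3\big)/\cos\beta .
\end{align*}
This has the form
\[
\dot\psi=\eps^7G,\qquad\dot Z=\mathsf AZ+\eps^4F,\qquad\mathsf AZ=(-Z_2,Z_3,-\sigma Z_1),
\]
where $F,G$ are smooth in $(\eps,\psi,Z)$ near zero and vanish for $(\psi,Z)=0$. Note that $\eps^4=3/(4\tau)$ and that $\eps^7$ is integrable in $\tau$. The eigenvalues of $\mathsf A$ are the cube roots of $\sigma$. So $\mathsf A$ is hyperbolic, and its stable space $E^s$ has dimension $1$ if $\sigma=-1$ and dimension $2$ if $\sigma=1$.

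Let $\Pi_s,\Pi_u$ be the spectral projections. The small bounded solutions on $[\tau_0,\infty)$ are the solutions of
\begin{align*}
\psi(\tau)&=\alpha-\int_\tau^\infty\eps^7G\,d\tau',\\
Z(\tau)&=e^{(\tau-\tau_0)\mathsf A}\xi+\int_{\tau_0}^\tau e^{(\tau-\tau')\mathsf A}\Pi_s\eps^4F\,d\tau'-\int_\tau^\infty e^{(\tau-\tau')\mathsf A}\Pi_u\eps^4F\,d\tau',
\end{align*}
with $(\alpha,\xi)\in\R\times E^s$ small. For large $\tau_0$ this is a smooth contraction on a small ball of bounded continuous functions. The differential at zero of its fixed point solves the linearized integral equations, and hence maps $\R\times E^s$ bijectively onto $\mathcal E_\sigma$. Evaluating at $\tau_0=\frac34R^{4/3}$ gives $\mathcal W_\sigma$, $ii)$ and $iii)$.

For $i)$, since $D\psi=-r^{-1}Z_1/\cos\beta$, it suffices to prove $\partial_\tau^jZ=O(\tau^{-j})$. Assume this for all orders below $j$. The function $Z^{(j)}=\partial^j_\tau Z$ is bounded by the equation, and it solves
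\[
\dot Z^{(j)}=\mathsf AZ^{(j)}+O(\tau^{-1})Z^{(j)}+O(\tau^{-j-1}).
\]
A bounded solution of $\dot v=\mathsf Av+O(\tau^{-p})$ is $O(\tau^{-p})$, because $\mathsf A$ is hyperbolic. Using this for $p=1,\dots,j$ in turn completes the induction.
\end{proof}

\section{Construction of self-similar solutions}\label{sec:ss}
We now match the two families of Section~\ref{sec:ode} at the radius $R$ of Proposition~\ref{prop:out}.

\subsection{Non-degeneracy}
\begin{lemma}\label{lem:nd}
Let $\sigma=\pm1$.
\begin{itemize}
\item[$i)$] The function $\psi_1$ does not belong to $\mathcal E_\sigma$.
\item[$ii)$] Under \eqref{hyp}, there is $\psi_\infty\in\mathcal E_\sigma$ which tends to zero at infinity and is not of the form $\Psi_{A,b}$.
\end{itemize}
\end{lemma}
\begin{proof}
By \eqref{frob}, $\psi_1=rf(r^4)$ with $f$ entire, non-constant, and $|f(\rho)|\le e^{C|\rho|^{1/3}}$. If $\psi_1$ were bounded, $f$ would be bounded on the positive axis. Since $1/3<1/2$, the Phragm\'en--Lindel\"of principle in the slit plane would make $f$ bounded on $\mathbb C$. This contradicts Liouville's theorem and proves $i)$.

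For $ii)$, let $\gamma_1,\dots,\gamma_4$ be the roots $1,3-n,\lambda,\bar\lambda$ of $P$. Put $K=\sqrt8$ if $\sigma=-1$ and $K=\sqrt8\,e^{i\pi/4}$ if $\sigma=1$, so that $K^4=-64\sigma$. The function
\[
\mathsf M(\zeta)=\frac{K^\zeta}{\Gamma(1+\zeta/4)}\prod_{i=1}^4\Gamma\Big(\frac{\zeta+\gamma_i}4\Big)
\]
is holomorphic and has no zeros in $\Re\zeta>n/2$. It satisfies
\[
P(-\zeta)\mathsf M(\zeta)=-\sigma(\zeta+4)\mathsf M(\zeta+4).
\]
By Stirling's formula, on closed vertical strips in this half-plane it is bounded by a polynomial times $e^{(\pi/4-3\pi/8)|\operatorname{Im}\zeta|}$. Therefore
\[
\psi(r)=\frac1{2\pi i}\int_{\Re\zeta=c}\mathsf M(\zeta)r^{-\zeta}\,d\zeta
\]
is independent of $c>n/2$, and by the functional equation it solves \eqref{lin4}. Moreover $D^j\psi=O(r^{-c})$ on $(0,\infty)$ for all $j$ and all $c>n/2$. Mellin inversion gives $\int_0^\infty r^n\psi\,dr=\mathsf M(n+1)\ne0$.

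Let $\psi_\infty$ be the real or imaginary part of $\psi$, chosen so that this integral is not zero. It decays rapidly with all derivatives, so it lies in $\mathcal E_\sigma$ and has $J(\infty)=0$. By \eqref{lin},
\[
J(0+)=-\sigma\Theta_*\int_0^\infty r^nD\psi_\infty\,dr=\sigma(n+1)\Theta_*\int_0^\infty r^n\psi_\infty\,dr\ne0 .
\]
On the other hand, every $\Psi_{A,b}$ has $J(0+)=0$.
\end{proof}

We encode the matching in two smooth functions $f_1,f_2$ near $0\in\R^4$. If $\sigma=-1$, they have independent differentials and $\mathcal W_{-1}=\{f_1=f_2=0\}$. If $\sigma=1$, then $f_1$ is a defining function of $\mathcal W_1$, and $f_2=\alpha$ on $\mathcal W_1$. In both cases $df_2\ne0$, where differentials are taken at zero. By Lemma~\ref{lem:nd}~$i)$ we can arrange, keeping these properties, that
\begin{equation}\label{norm}
df_1(\Psi_{0,1})=1,\qquad df_2(\Psi_{0,1})=0 .
\end{equation}

\subsection{Proof of Theorem~\ref{thm:ss}}
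For both signs $df_2(\psi_\infty)=0$; when $\sigma=1$ this is Proposition~\ref{prop:out}~$iii)$. The functions $\Psi_{A,b}$ and $\psi_\infty$ span the four-dimensional solution space of \eqref{lin}. Hence the real-linear map $A\mapsto df_2(\Psi_{A,0})$ is not zero.

Fix $B>1+\max_{|A|=|A_0|}|df_1(\Psi_{A,0})|$. For the curves of Proposition~\ref{prop:in} we obtain, with some $c>0$ and $\vartheta\in\R$,
\begin{align*}
a^{-n/2}f_1(Y(R))&=b+df_1(\Psi_{A_0a^{-i\omega},0})+o(1),\\
a^{-n/2}f_2(Y(R))&=c\cos(\omega\log a+\vartheta)+o(1).
\end{align*}
Put $a_j=e^{-(j\pi+\vartheta)/\omega}$. Let $j$ be large and
\begin{equation}\label{alpha}
|\alpha|\le\tfrac c2\,a_{j+1}^{n/2}.
\end{equation}
On the rectangle $[a_{j+1},a_j]\times[-B,B]$, the continuous function $f_1(Y(R))$ has opposite strict signs on the sides $b=\pm B$. The function $f_2(Y(R))-\alpha$ has opposite strict signs on the other two sides. By the Poincar\'e--Miranda theorem, $(f_1,f_2)=(0,\alpha)$ at an interior point.

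If $\sigma=-1$ we take $\alpha=0$. In either case $Y(R)\in\mathcal W_\sigma$. By Propositions~\ref{prop:in} and~\ref{prop:out}, the curve then runs through the open quadrant with $r$ strictly increasing from $a$ to infinity. It generates a properly embedded, asymptotically conical solution of \eqref{SS} of type I. Different $j$ give different solutions, because $a$ is the distance from the origin.

For $\sigma=-1$ the asymptotic angles tend to zero together with $Y(R)$, which proves $i)$. For $\sigma=1$ the asymptotic cone is $C_\alpha$, and counting the indices $j$ that satisfy \eqref{alpha} gives $ii)$ for type I. Type II follows by exchanging $(x,k)$ with $(y,l)$. \qed

\subsection{The two-dimensional case}
\begin{prop}\label{prop:2d}
Let $(k,l)=(1,0)$. For every small $\alpha>0$, an expander of each type is asymptotic to $C_\alpha$.
\end{prop}
\begin{proof}
\emph{Step 1: the linear profile.} For $u=r\psi$, equation \eqref{lin4} is $\Delta^2u+u-ru_r=0$ on $\R^2$, and the linearization of $Z$ is $(u-ru_r,\ r^{2/3}u_{rr},\ r^{1/3}(\Delta u)_r)$. A smooth radial solution is
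\[
U(X)=e^{-\Delta^2/4}|X|=\frac1{2\pi}\int_{\R^2}\frac{1-e^{-|\xi|^4/4}\cos(\xi\cdot X)}{|\xi|^3}\,d\xi>0 .
\]
The kernel of $e^{-\Delta^2/4}$ is a radial Schwartz function of integral one, so Taylor expansion gives $\partial_r^j(U-r)=O(r^{-1-j})$. Thus $\Psi_*=U/(rU(0))$ belongs to $\mathcal E_1$, tends to $1/U(0)$, and has a positive infimum. Put $b_*=\Delta U(0)/U(0)$.

\emph{Step 2: the curves near the origin.} Let $\delta>0$ be small and $|b-b_*|\le1$. We start with $H=\delta b$ and $J=0$ from one of two points. For type I, we take $(x,y,\theta)=(0,\delta,0)$ and set $a=0$. For type II, we take $(x,y,\theta)=(a,0,\pi/2)$, where $a$ is small and $a\log(1/a)=\delta$. There \eqref{ode} is regular, and by uniqueness the curve is symmetric in the $x$-axis, so it generates a smooth surface.

In both cases the curve is initially a graph over $x>a$, on which
\[
(x\sin\theta)_x=xH,\qquad J_x=-x(y-xy_x),\qquad H_x=\frac{J}{x\cos\theta}.
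\]
Suppose that $|H|\le(|b_*|+2)\delta$ on $[a,x]$, where $x\le1$. Then $|\sin\theta-a/x|\le C\delta(x-a)$. Hence $\cos^2\theta=(1-a^2/x^2)(1+O(\delta))$ and
\begin{equation}\label{cat}
\begin{split}
y_x&=\frac{a(1+O(\delta))}{\sqrt{x^2-a^2}}+O(\delta x),\\
y&=y(a)+(1+O(\delta))\,a\operatorname{arccosh}\frac xa+O\big(\delta(x^2-a^2)\big),
\end{split}
\end{equation}
where the terms with a factor $a$ are absent for type I. It follows that $|y|\le C\delta$, $|J|\le C\delta x\sqrt{x^2-a^2}$ and $|H_x|\le C\delta x$. This improves the assumed bound on $H$ up to a fixed small $x_0$, so all these estimates hold on $[a,x_0]$.

As in Proposition~\ref{prop:in}, the curve reaches $r=R$, and $y/\delta$ converges along subsequences to a solution $u$ of the linear equation. The estimates above give $u=1+O(r^2)$, $\Delta u=b+O(r^2)$ and $|u_r|+|(\Delta u)_r|=O(r)$. Integrating from the origin as in Lemma~\ref{lem:char} shows that these conditions determine $u$. Therefore, uniformly in $b$,
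\[
Y(R)=\delta\big(\Psi_*+(b-b_*)\Psi_{0,1}+o(1)\big).
\]

\emph{Step 3: matching and embeddedness.} By \eqref{norm},
\[
\delta^{-1}(f_1,f_2)(Y(R))=(b-b_*,\,1/U(0))+o(1).
\]
Apply the Poincar\'e--Miranda theorem on $\frac12U(0)\alpha\le\delta\le2U(0)\alpha$, $|b-b_*|\le1$. We obtain $(f_1,f_2)=(0,\alpha)$ at a point where $b=b_*+o(1)$.

It remains to check that $y>0$ for $x>a$. For type I this follows from \eqref{cat} on a fixed small interval $(0,x_1]$. For type II, \eqref{cat} gives $y\ge\frac a2\log\frac xa-C\delta(x^2-a^2)$. This is positive for $a<x\le\sqrt a$, because $\log\frac xa\ge\frac{x^2-a^2}{2x^2}$. For $\sqrt a\le x\le x_1$ it is at least $\delta(\frac14-Cx_1^2)>0$. Beyond $x_1$, Step~2 and Proposition~\ref{prop:out}~$ii)$ give $\psi/\delta\to\Psi_*$ uniformly, and $\inf\Psi_*>0$.
\end{proof}

\section{Spectral analysis of the linearized flow}\label{sec:spec}
Let $\Sigma$ be any shrinker or expander asymptotic to a cone $C$, and let $M_t=(4|t|)^{1/4}\Sigma$ for $\sigma t>0$. No symmetry is used in this section. Away from the origin, $M_t$ extends smoothly to $t=0$ with $M_0=C$: spatial derivatives converge by assumption, and time derivatives by \eqref{SD}. Since $0\notin\Sigma$, we have $|X|\ge c|t|^{1/4}$ on $M_t$.

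Denote by $\partial_t$ the derivative along normal trajectories. The normal graph of a small function $u$ over a moving hypersurface solves \eqref{SD} if and only if
\begin{equation}\label{F}
\mathcal F(u):=\partial_tu+V+\frac{u\,\partial_t\nu\cdot\nu_u+\Delta_uH_u}{\nu\cdot\nu_u}=0,
\end{equation}
where the subscript $u$ refers to the graph. The linearization at zero is $\cP=\partial_t+\Delta^2+{}$(terms of order at most three).

\subsection{Weighted estimates}
Fix a small $c_1>0$. Around a point $(X_0,t_0)$ of the flow, rescale the region $|X-X_0|<c_1|X_0|$, $|t-t_0|<(c_1|X_0|)^4$ parabolically by the factor $|X_0|^{-1}$. By self-similarity and compactness, the rescaled flows are uniformly smooth families of graphs.

For $j\in\{0,4\}$ and a weight $\Lambda(|X|)$, let $\|u\|_{j,\Lambda}$ be the supremum over $(X_0,t_0)$ of $\Lambda(|X_0|)^{-1}$ times the parabolic $C^{j+1/2,(j+1/2)/4}$ norm of $u$ on the rescaled region. We use the same notation for the spatial norm of a function at one time. If $\Lambda=|X|^\mu$ we write $\|u\|_{j,\mu}$, and we call the corresponding space $\mathcal C^j_\mu$.

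We need two classical facts about operators of the form $\cP$ with smooth coefficients \cite{So,Am}.
\begin{itemize}
\item[(S1)] The H\"older norm of order $4+\frac12$ of $u$ on a cylinder is bounded in terms of $\sup|u|$ and the H\"older norm of order $\frac12$ of $\cP u$ on a larger cylinder. If the latter meets the initial time, one adds the $C^{4+1/2}$ norm of the initial datum.
\item[(S2)] On a complete manifold of bounded geometry, if the coefficients are bounded with all derivatives, the Cauchy problem is uniquely and boundedly solvable in these H\"older spaces. The bound is uniform over time intervals of bounded length.
\end{itemize}

\begin{lemma}\label{lem:apriori}
Let $\mu\in(1,2)$, and let $\Lambda$ be one of $1$, $|X|^2$, $|X|^\mu+|X|^2$. Let $I=[t',t'']\subset\{\sigma t>0\}$. For an initial datum of finite norm $\|\cdot\|_{4,\Lambda}$ and a source of finite norm $\|\cdot\|_{0,|X|^{-4}\Lambda}$, the Cauchy problem for $\cP$ on $I$ has a unique solution with $\|u\|_{4,\Lambda}<\infty$, and it depends boundedly on the data. Moreover, with $C$ and $K_0$ independent of $I$,
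\begin{equation}\label{apriori}
\|u\|_{4,\Lambda}\le C\Big(\|u(t')\|_{4,\Lambda}+\|\cP u\|_{0,|X|^{-4}\Lambda}+\sup_{t\in I,\ |X|\le K_0|t|^{1/4}}\frac{|u|}{\Lambda}\Big).
\end{equation}
\end{lemma}
\begin{proof}
On $I$, the hypersurfaces $M_t$ have bounded geometry, and (S2) applies to $\Lambda^{-1}\cP\Lambda$. This gives a unique solution, with $u/\Lambda$ bounded. Applying (S1) on the rescaled regions shows that $\|u\|_{4,\Lambda}$ is finite. It also proves \eqref{apriori} with the supremum taken over all points.

Since $|V|\le C|X|^{-3}$, we have $|\partial_t|X|^4|\le C$. Start from a point with $|X|>K_0|t|^{1/4}$, and follow its normal trajectory backward in time until it reaches $t'$ or the set $\{|X|\le K_0|t|^{1/4}\}$. For large $K_0$, the radius changes by at most a factor two, and the elapsed time is at most $CK_0^{-4}|X|^4$. Along the way $|\partial_tu|\le C|X|^{-4}\Lambda\|u\|_{4,\Lambda}$. So $|u|/\Lambda$ at the starting point is bounded by the right-hand side of \eqref{apriori} plus $CK_0^{-4}\|u\|_{4,\Lambda}$. The last term is absorbed when $K_0$ is large.
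\end{proof}

\subsection{Sources near the vertex}
\begin{prop}\label{prop:model}
The following holds for all $\mu\in(1,2)$ outside a countable set, and for every $K>0$. There is a linear map $f\mapsto v$, defined for $f\in\mathcal C^0_{\mu-4}$ supported in $\{|X|\le K|t|^{1/4}\}$, such that $\cP v=f$ and
\[
\|v\|_{4,\mu}\le C_K\|f\|_{0,\mu-4}\qquad\text{on }\{|X|\le1,\ |t|\le\tfrac14\}.
\]
If $\sigma=1$, then $v=0$ at $t=0$.
\end{prop}
\begin{proof}
\emph{Step 1: the essential spectrum.} Let $t_j=\frac\sigma4 16^{\sigma j}$ for $j\in\mathbb Z$. These times increase with $j$, and $M_{t_j}=2^{\sigma j}\Sigma$. Put $d=1-\sigma$, and let $\mathcal X$ be the space of functions on $\Sigma$ with finite norm $\|\cdot\|_{4,d}$. For $v\in\mathcal X$, solve $\cP u=0$ with $u(t_0)=v$, and set $\mathcal Uv=u(t_1,2^\sigma\cdot)$. By self-similarity, $\mathcal U^jv=u(t_j,2^{\sigma j}\cdot)$. Hence \eqref{apriori} gives
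\[
\|\mathcal U^jv\|\le C2^{\sigma dj}\big(\|v\|+[v]_j\big),\qquad j\ge1,
\]
where $C$ is independent of $j$, and $[v]_j$ is the supremum of $|X|^{-d}|u|$ over a compact set.

By the Arzel\`a--Ascoli theorem, the unit ball of $\mathcal X$ is totally bounded for the seminorm $[\,\cdot\,]_j$. Its image under $\mathcal U^j$ is thus covered by finitely many balls of radius $3C2^{\sigma dj}$. Nussbaum's formula \cite{Nu} states that the essential spectral radius is the limit of the $j$-th roots of the infimal such radii. So outside the disc of radius $2^{\sigma d}$ the spectrum of $\mathcal U$ consists of isolated eigenvalues. For both signs $2^{\sigma\mu}>2^{\sigma d}$. Excluding countably many $\mu$, the circle of radius $2^{\sigma\mu}$ therefore misses the spectrum. Let $\Pi_<$ and $\Pi_>$ be the Riesz projections for its interior and exterior.

\emph{Step 2: the solution.} Solve $\cP u=f$ on $[t_j,t_{j+1}]$ with zero initial datum, and let $g_j=u(t_{j+1},2^{\sigma(j+1)}\cdot)$. By scaling and the support assumption, $\|g_j\|\le C_K2^{\sigma\mu j}\|f\|$. The sums
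\[
v_j=\sum_{i<j}\mathcal U^{j-1-i}\Pi_<g_i-\sum_{i\ge j}\mathcal U^{j-1-i}\Pi_>g_i
\]
converge geometrically, obey the same bound, and satisfy $v_{j+1}=\mathcal Uv_j+g_j$. Thus there is a solution of $\cP v=f$ for $\sigma t>0$ with $v(t_j,2^{\sigma j}\cdot)=v_j$, and
\begin{equation}\label{vbound}
|v|\le C_K|t|^{\mu/4}\big(|X|/|t|^{1/4}\big)^d\|f\|.
\end{equation}

If $\sigma=1$, then $d=0$ and $|v|\le C_Kt^{\mu/4}\|f\|\le C_K|X|^\mu\|f\|$. Near a point of $C\setminus\{0\}$ at $t=0$, the extension of $v$ by zero is a distributional solution of the homogeneous equation, and hence smooth. The claim follows from (S1).

If $\sigma=-1$, apply \eqref{apriori} on $[t_0,t_j]$ with $\Lambda=|X|^\mu+|X|^2$. The supremum in it is controlled by \eqref{vbound}, uniformly in $j$. Let $j\to\infty$.
\end{proof}

\section{Localization procedure}\label{sec:loc}
We keep the setting of Section~\ref{sec:spec}. Let $N\subset B_4$ be a compact embedded hypersurface, smooth away from $0$, that coincides with $C$ in $B_2$.

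For small $\sigma t>0$ we define a smooth closed embedded hypersurface $N_t$ as follows. In $B_1$ it equals $M_t$. Outside $B_2$ it is the normal graph of $-t\Delta H_N$ over $N$. In between we interpolate the two graph functions with a fixed cutoff. Both have time derivative $-\Delta H_N$ at $t=0$. Therefore, defining $\mathcal F$, $\cP$ and the norms with respect to $N_t$, we have
\[
\mathcal F(u)=e+\cP u+\mathcal Q(u),
\]
where $e$ is smooth up to $t=0$, vanishes at $t=0$, and is supported in $\{|X|\ge1\}$. On a region rescaled by $|X_0|^{-1}$, the graph function has size $|X_0|^{\mu-1}\|u\|_{4,\mu}$. Hence, for $\mu>1$ and small $u,v$,
\begin{equation}\label{quad}
\|\mathcal Q(u)-\mathcal Q(v)\|_{0,\mu-4}\le C(\|u\|_{4,\mu}+\|v\|_{4,\mu})\|u-v\|_{4,\mu}.
\end{equation}
Fix a smooth function $\chi$ on $[0,\infty)$, equal to one on $[0,1]$ and supported in $[0,2)$.

\subsection{The equation on a closed hypersurface}
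\begin{prop}\label{prop:inv}
Let $\mu$ be as in Proposition~\ref{prop:model}. For some $T_0>0$, the operator $\cP:\mathcal C^4_\mu\to\mathcal C^0_{\mu-4}$ on $(N_t)_{0<\sigma t\le T_0}$ has a bounded right inverse $\mathcal R$. If $\sigma=1$, then $\mathcal Rf=0$ at $t=0$.
\end{prop}
\begin{proof}
\emph{Step 1: away from the vertex.} Take a radial dyadic partition of unity $(\chi_i)_{i\ge0}$ on $B_4\setminus\{0\}$. Take also cutoffs $\tilde\chi_i$, equal to one on the support of $\chi_i$ and supported in $\{2^{-i-2}\le|X|\le2^{-i+2}\}$, all with scale-invariant bounds. Let $\eta>0$ be small.

On the time interval $0\le\sigma t\le\min\{T_0,512\,\eta\,16^{-i}\}$, the part of $N_t$ near the support of $\tilde\chi_i$ is a graph over $N$. After rescaling by $2^i$, only finitely many different pieces occur. Embed each in a closed manifold and extend the coefficients of $\cP$. By (S2) we find $u_i$, vanishing at the left endpoint of the interval, with $\cP u_i=\chi_if$ near the support of $\tilde\chi_i$. It satisfies $\|u_i\|_{4,\mu}\le C\|f\|_{0,\mu-4}$, with $C$ independent of $i,\eta,T_0$.

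The commutator $[\cP,\tilde\chi_i]$ has order three, and the rescaled time interval has length $O(\eta)$. By interpolation, the weighted supremum of $[\cP,\tilde\chi_i]u_i$ is $O(\eta^{3/8})\|f\|$, and its weighted H\"older seminorm is $O(\eta^{1/4})\|f\|$. The cutoff $\chi^{\rm out}=\chi(|t|/(\eta|X|^4))$ has H\"older seminorm $O(\eta^{-1/8})$, and $\bar v=\sum_i\tilde\chi_iu_i$ is defined on its support. Therefore
\[
\cP(\chi^{\rm out}\bar v)=f-f^{\rm in}+O(\eta^{1/4})\|f\|\quad\text{in }\mathcal C^0_{\mu-4},\qquad f^{\rm in}=(1-\chi^{\rm out})f-[\cP,\chi^{\rm out}]\bar v .
\]
Here $\|f^{\rm in}\|\le C_\eta\|f\|$, and $f^{\rm in}$ is supported in $\{|X|\le\eta^{-1/4}|t|^{1/4}\}$.

\emph{Step 2: near the vertex.} Let $\rho>0$ be small, and take $T_0$ with $\eta^{-1/4}T_0^{1/4}\le\rho$. Then $f^{\rm in}$ is supported in $B_\rho$, where $N_t=M_t$. Extend it to $|t|>T_0$ as a time-independent function of $X/|t|^{1/4}$, multiplied by $\chi(|t|/T_0)$. Proposition~\ref{prop:model} gives $v$ with $\cP v=f^{\rm in}$ and $\|v\|_{4,\mu}\le C_\eta\|f\|$ in $B_1$.

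Let $\chi^{\rm in}$ be a fixed smooth function of $\log|X|/\log\rho$, equal to one on $B_\rho$ and supported in $B_1$. Its scale-invariant derivatives are $O(1/|\log\rho|)$. Thus
\[
\big\|\cP(\chi^{\rm out}\bar v+\chi^{\rm in}v)-f\big\|_{0,\mu-4}\le\Big(C\eta^{1/4}+\frac{C_\eta}{|\log\rho|}\Big)\|f\|_{0,\mu-4}.
\]
Choose $\eta$ and then $\rho$ so that the factor is at most $\frac12$. The construction is linear in $f$, and a Neumann series gives $\mathcal R$. If $\sigma=1$, both $\bar v$ and $v$ vanish at $t=0$.
\end{proof}

\begin{prop}\label{prop:nonlin}
Let $\mu$ be as above, and let $T>0$ be small.
\begin{itemize}
\item[$i)$] If $\sigma=-1$, there is a solution of $\mathcal F(u)=0$ on $[-T,0)$ with $\|u\|_{4,\mu}\le CT^{7/8}$.
\item[$ii)$] If $\sigma=1$ and $u_0$ is a function on $N$ with $\|u_0\|_{4,\mu}$ small, there is a solution on $(0,T]$ with $u(0)=u_0$ and $\|u\|_{4,\mu}\le C(T^{7/8}+\|u_0\|_{4,\mu})$.
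\end{itemize}
\end{prop}
\begin{proof}
In case $i)$ let $\bar u=0$. In case $ii)$ let $\bar u=\chi^{\rm out}\,u_0\circ\pi$, where $\pi$ is the nearest point projection onto $N$; then $\|\bar u\|_{4,\mu}\le C\|u_0\|_{4,\mu}$. Since $e$ vanishes at $t=0$, we have $\|\chi(|t|/T)e\|_{0,\mu-4}\le CT^{7/8}$. By \eqref{quad}, the map
\[
f\mapsto-\chi(|t|/T)e-\cP\bar u-\mathcal Q(\bar u+\mathcal Rf)
\]
is a contraction on a ball of radius $C(T^{7/8}+\|\bar u\|_{4,\mu})$ in $\mathcal C^0_{\mu-4}$, over the fixed interval $0<\sigma t\le T_0$. For its fixed point, $u=\bar u+\mathcal Rf$ solves $\mathcal F(u)=0$ when $|t|\le T$.
\end{proof}

\subsection{Proofs of Theorems~\ref{thm:main} and~\ref{thm:R3}}
Let $k=1$ and $l=n-2$. Given a cone $C_\alpha$, we take for $N$ the hypersurface with the following profile. It follows the ray of $C_\alpha$ up to $r=2$, turns smoothly within $2\le r\le3$, and then follows the circle $r=3$ down to the $x$-axis. If $\Sigma$ has type I, the profile of $N_t$ joins the two axes, so $N_t\cong S^n$. If $\Sigma$ has type II, both ends of the profile lie on the $x$-axis, so $N_t\cong S^1\times S^{n-1}$. We always use outer normals.

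\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Theorem~\ref{thm:ss}, for large $j$ the cone $C_{\alpha_j}$ is the asymptotic cone of a shrinker of type I and of distinct expanders $\Sigma_1,\dots,\Sigma_{2m}$, with $m$ of each type. Choose $\mu\in(1,2)$ admissible for all these $2m+1$ profiles.

Apply Proposition~\ref{prop:nonlin}~$i)$ to the shrinker. The solution has a trace $u_0$ on $N$ at $t=0$, with $\|u_0\|_{4,\mu}\le CT^{7/8}$. For small $T$ we may apply part $ii)$ to every $\Sigma_i$ with this same $u_0$. Let $\Gamma^i_t$, $|t|\le T$, be the resulting normal graphs. They coincide for $t\le0$.

Each $N_t$ has a tubular neighborhood of width comparable to $|X|$, and $|u|/|X|+|\nabla u|$ is small. So for $t\ne0$ the graphs are embedded and diffeomorphic to $N_t$. Away from $(0,0)$, they are local graph solutions of \eqref{SD} of parabolic H\"older class $4+\frac12$. This holds also across $t=0$, because the traces agree and the equation determines the time derivative. Interior regularity makes them smooth for $t>-T$, and we replace $T$ by $T/2$. The area of $\Gamma^i_t\cap B_\rho$ is $O(\rho^n)$ uniformly in $t$. Hence area and volume are continuous at $t=0$, and Definition~\ref{def} is satisfied.

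Finally, $|u|\le C|X|^\mu$ with $\mu>1$ implies that $(4t)^{-1/4}\Gamma^i_t\to\Sigma_i$ locally as $t\downarrow0$. The $\Sigma_i$ are distinct. After decreasing $T$, the solutions are therefore pairwise different at every $t\in(0,T]$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:R3}]
Let $n=2$, and apply Proposition~\ref{prop:nonlin}~$ii)$ with $u_0=0$ to the two expanders of Proposition~\ref{prop:2d}. As in the previous proof, we obtain two solutions in the sense of Definition~\ref{def} that start from $N$. The expander of type I gives spheres, and the one of type II gives tori.
\end{proof}

\begin{thebibliography}{WMVD}
\bibitem[Al]{Al} H.~Alencar, Minimal hypersurfaces of $\R^{2m}$ invariant by $SO(m)\times SO(m)$, \emph{Trans. Amer. Math. Soc.} 337 (1993).
\bibitem[Am]{Am} H.~Amann, Cauchy problems for parabolic equations in Sobolev--Slobodeckii and H\"older spaces on uniformly regular Riemannian manifolds, \emph{J. Evol. Equ.} 17 (2017).
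\bibitem[ACI]{ACI} S.~Angenent, D.~Chopp, T.~Ilmanen, A computed example of nonuniqueness of mean curvature flow in $\R^3$, \emph{Comm. Partial Differential Equations} 20 (1995).
\bibitem[AIV]{AIV} S.~Angenent, T.~Ilmanen, J.~J.~L.~Vel\'azquez, Fattening from smooth initial data in mean curvature flow, manuscript.
\bibitem[AK]{AK} S.~Angenent, D.~Knopf, Ricci solitons, conical singularities, and nonuniqueness, \emph{Geom. Funct. Anal.} 32 (2022).
\bibitem[BBW]{BBW} A.~Bernoff, A.~Bertozzi, T.~Witelski, Axisymmetric surface diffusion: dynamics and stability of self-similar pinchoff, \emph{J. Stat. Phys.} 93 (1998).
\bibitem[CDS]{CDS} O.~Chodosh, J.~Daniels-Holgate, F.~Schulze, Mean curvature flow from conical singularities, \emph{Invent. Math.} 238 (2024).
\bibitem[CRS]{CRS} C.~Collot, P.~Rapha\"el, J.~Szeftel, On the stability of type I blow up for the energy super critical heat equation, \emph{Mem. Amer. Math. Soc.} 260 (2019).
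\bibitem[EMS]{EMS} J.~Escher, U.~Mayer, G.~Simonett, The surface diffusion flow for immersed hypersurfaces, \emph{SIAM J. Math. Anal.} 29 (1998).
\bibitem[Il]{Il} T.~Ilmanen, Lectures on mean curvature flow and related equations, arXiv:2601.21952.
\bibitem[IW]{IW} T.~Ilmanen, B.~White, Fattening in mean curvature flow, preprint (2024).
\bibitem[JS]{JS} H.~Jia, V.~\v Sver\'ak, Are the incompressible 3d Navier--Stokes equations locally ill-posed in the natural energy space?, \emph{J. Funct. Anal.} 268 (2015).
\bibitem[JL]{JL} D.~Joseph, T.~Lundgren, Quasilinear Dirichlet problems driven by positive sources, \emph{Arch. Rational Mech. Anal.} 49 (1973).
\bibitem[KL]{KL} H.~Koch, T.~Lamm, Geometric flows with rough initial data, \emph{Asian J. Math.} 16 (2012).
\bibitem[LZ]{LZ} T.-K.~Lee, X.~Zhao, Closed mean curvature flows with asymptotically conical singularities, preprint (2024).
\bibitem[Mu]{Mu} W.~W.~Mullins, Theory of thermal grooving, \emph{J. Appl. Phys.} 28 (1957).
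\bibitem[Nu]{Nu} R.~Nussbaum, The radius of the essential spectrum, \emph{Duke Math. J.} 37 (1970).
\bibitem[Sa]{Sa} E.~Sandine, Hunter self-similar implosion profiles for the gravitational Euler--Poisson system, arXiv:2310.18870.
\bibitem[So]{So} V.~A.~Solonnikov, On boundary value problems for linear parabolic systems of differential equations of general form, \emph{Proc. Steklov Inst. Math.} 83 (1965).
\bibitem[St]{St} M.~Stolarski, Closed Ricci flows with singularities modeled on asymptotically conical shrinkers, preprint (2022).
\bibitem[WMVD]{WMVD} H.~Wong, M.~Miksis, P.~Voorhees, S.~Davis, Universal pinch off of rods by capillarity-driven surface diffusion, \emph{Scripta Mater.} 39 (1998).
\end{thebibliography}

\end{document}
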